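\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}

\title{Fourier-Mukai partners of symplectic varieties and minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Kawamata's conjecture on the finiteness of Fourier-Mukai partners
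for all holomorphic symplectic varieties, in particular for all projective
hyperk\"ahler manifolds, and for good minimal models whose Iitaka fibers have
dimension at most two.
\end{abstract}

\section{Introduction}

This paper takes up a conjecture which Kawamata made in \cite{DK} and
proved for toric varieties in \cite{toricII}: a smooth complex projective
variety should have only finitely many Fourier-Mukai partners, i.e., smooth
projective varieties with an equivalent derived category.
The conjecture holds for surfaces (\cite{BM}, \cite{DK}) and for abelian
varieties (\cite{Orlov}, \cite{HN}), and the set of partners is always
countable (\cite{AnelToen}).
But Lesieutre found rational threefolds with infinitely many partners
(\cite{Lesieutre}).
The conjecture remains open for minimal models, where it is the derived
counterpart of the finiteness of minimal models, and the central case is
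that of trivial canonical class.

In \S 2 we prove the conjecture for every smooth projective variety with a
holomorphic symplectic form.
This includes all projective hyperk\"ahler manifolds, whether or not their
deformation type is a known one.
We make no assumption on the fundamental group, the Betti numbers or the
partner.
Beckmann proved finiteness for manifolds of $K3^{[n]}$-type by constructing
an invariant lattice adapted to that type (\cite{Beckmann}).
Like him, we start from Taelman's discovery that the
Looijenga-Lunts-Verbitsky algebra is governed by Hochschild cohomology
(\cite{Taelman}; see also \cite{Leijnse} for general symplectic varieties).
We show that each partner defines a rational parabolic subgroup of one
reductive group attached to the category, so that the partners lie over
finitely many cusps.
A cusp determines the N\'eron-Severi lattice with its intersection form,
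and from this we obtain a polarization of bounded degree.
The last step uses the work of Amerik-Verbitsky and Markman-Yoshioka on the
ample cone.
Their results need $b_2 \ge 5$, and we supply an argument for $b_2=4$.

In \S 3 we treat smooth projective varieties with semiample canonical class.
We prove that the partners fall into finitely many birational classes,
provided that the Iitaka fiber has finitely many partners and these satisfy
the cone conjecture.
This applies when the fiber is hyperk\"ahler, abelian, or of dimension at
most two.
In the last case we obtain the full conjecture.
The closest earlier results are Toda's description of the partners of
threefolds of positive Kodaira dimension (\cite{Toda}) and Takamatsu's work
on twists of hyperk\"ahler varieties (\cite{Takamatsu}), which also uses the
cone conjecture to control forms over a non-closed field.

We do not prove the conjecture for all minimal models.
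In particular our method does not apply to simply connected Calabi-Yau
manifolds of dimension at least three.

\section{Symplectic varieties}

We work over $\C$, and equivalences are exact and $\C$-linear.
We write $\NS(Y)$ for the N\'eron-Severi group modulo torsion, and call the
polynomial $x \mapsto x^{\dim Y}$ on it the \emph{degree form}.
A \emph{hyperk\"ahler manifold} means an irreducible holomorphic symplectic
manifold, possibly a K3 surface, and $q$ denotes its Beauville-Bogomolov
form.

\begin{Thm}\label{symplectic}
Let $X$ be a smooth projective variety which admits a holomorphic symplectic
form.
Then $X$ has only finitely many Fourier-Mukai partners up to isomorphism.
\end{Thm}

\begin{proof}
Let $n=\dim X$ and let $Y$ be a partner.
Then $\dim Y=n$ and $\omega_Y \cong \cO_Y$.
The expressions ``bounded'' and ``finitely many'' always refer to $X$ being
fixed and $Y$ being varied.
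We begin by collecting known facts about a smooth projective $n$-fold $Z$
with trivial canonical bundle.

\vskip .5pc

(a) Let $h_Z$ and $h'$ be the operators on $H^*(Z,\C)$ which act on $H^{p,q}$
by $p+q-n$ and $q-p$ respectively.
The Mukai vectors $\operatorname{ch}(e)\sqrt{\operatorname{td}(Z)}$ of the
classes $e \in K^0_{\rm top}(Z) \oplus K^1_{\rm top}(Z)$ form a lattice
$\Lambda$ in $H^*(Z,\Q)$.
The Mukai pairing is
$\langle v,w \rangle=\sum_k (\sqrt{-1})^k\int_Z v_k w$, where $v_k$ is the
component of degree $k$.
The space
\[
HT^2(Z)=H^2(\cO_Z) \oplus H^1(T_Z) \oplus H^0(\textstyle\bigwedge^2T_Z)
\]
acts on $H^*(Z,\C)$ by cup product and contraction.
We let $\mathfrak a(Z) \subset \End H^*(Z,\C)$ be the Lie algebra generated
by these operators and their complex conjugates.

An equivalence induces an isomorphism $H^*(X,\Q) \cong H^*(Y,\Q)$ which
preserves $h'$, the Mukai pairing, the lattice $\Lambda$ (\cite{AT} \S 2),
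and the space of operators $HT^2$ (\cite{CRV}, \cite{MS}; see
\cite{Taelman}).
We identify the two cohomology groups with a single space $V$, and write
$\mathfrak a=\mathfrak a(X)=\mathfrak a(Y)$.
The gradings $h_X$ and $h_Y$ of $V$ are in general different.

\vskip .5pc

(b) By \cite{Beauville} there is an \'etale Galois covering
$M=A \times \prod_i S_i \to Z$, where $A$ is an abelian variety and each
$S_i$ is either hyperk\"ahler or a simply connected Calabi-Yau manifold of
dimension at least $3$ with no holomorphic forms of intermediate degree.
The Galois group $G$ acts separately on $A$ and on $\prod S_i$, and permutes
the factors $S_i$.
We take the unique minimal such covering, for which no nontrivial element of
$G$ acts by a translation on $A$ and trivially on $\prod S_i$.
Let $G_i$ be the stabilizer of the factor $S_i$.
We have $H^*(Z,\Q)=H^*(M,\Q)^G$ and
\[
HT^2(Z)=HT^2(M)^G, \qquad HT^2(M)=HT^2(A) \oplus \bigoplus_i HT^2(S_i).
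\]

\vskip .5pc

(c) Suppose that all the $S_i$ are hyperk\"ahler.
Let $\mathfrak g(S_i)$ be the Looijenga-Lunts-Verbitsky algebra, and put
\[
\mathfrak g=\mathfrak{so}(H^1(A,\Q) \oplus H^1(A,\Q)^*) \oplus
\bigoplus_i \mathfrak g(S_i),
\]
where the first summand acts on $H^*(A,\Q)$ by the spinor representation.
Then $\mathfrak g$ is a semisimple subalgebra of $\End H^*(M,\Q)$ normalized
by $G$.
It contains $h=h_M$ and the dual Lefschetz operators of ample classes, and
$h' \in \mathfrak g_{\C}$.
Both $\ad h$ and $\ad h'$ have eigenvalues in $\{-2,0,2\}$, and their
eigenspaces for the eigenvalue $2$ are $H^2(M)$ and $HT^2(M)$ respectively
(\cite{LL}, \cite{Taelman}).

The algebra $\mathfrak g^G$ is reductive and acts on $H^*(Z,\Q)$.
Let $\mathfrak l$ (resp.\ $\mathfrak l'$) be the sum of the simple ideals of
$\mathfrak g^G_{\C}$ on which $\ad h$ (resp.\ $\ad h'$) is not zero.
Each of them is generated by its eigenspaces for the eigenvalues $\pm 2$.
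Hence $\mathfrak l$ is defined over $\Q$ and contains $H^2(Z)$, the dual
Lefschetz operators of the ample classes of $Z$, and $h$.
Similarly $\mathfrak l'$ is defined over $\R$, and its image in
$\End H^*(Z,\C)$ is $\mathfrak a(Z)$.

\vskip .5pc

We apply these facts first to $X$.

\begin{Lem}\label{onX}
(1) The algebra $\mathfrak a$ is semisimple, is defined over $\Q$, and
contains $h'$.

(2) Let $N$ be a nilpotent endomorphism of $V_{\R}$ which is skew for the
Mukai pairing and commutes with $\mathfrak a$.
Then $N=0$.
\end{Lem}

\begin{proof}
Let $\sigma$ be a symplectic form on $X$.
Its existence implies that all the $S_i$ are hyperk\"ahler.
The cup product with $\sigma$ and the contraction with the bivector
$\sigma^{-1}$ are eigenvectors of both $\ad h$ and $\ad h'$ with nonzero
eigenvalues.
So they belong to $\mathfrak l \cap \mathfrak l'$.
Their commutator is, up to sign, the operator $p-n/2=(h-h')/2$.
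By complex conjugation $(h+h')/2$ also belongs to
$\mathfrak l \cap \mathfrak l'$.
Thus $h \in \mathfrak l'$ and $h' \in \mathfrak l$, whence
$\mathfrak l=\mathfrak l'$.
This proves (1).

It follows also that $\mathfrak a$ contains the Lefschetz
$\mathfrak{sl}_2$-triple of an ample class on $X$.
Therefore $N$ preserves the degree, the Hodge decomposition and the Lefschetz
decomposition of $H^*(X)$, and it is skew for the Poincar\'e pairing.
By the Hodge-Riemann relations it is skew for a positive definite form.
So it is semisimple, and $N=0$.
\end{proof}

From now on $M$, $G$ and $S_i$ refer to $Y$.
The cup product with a class in $H^2(Y,\R)$ is nilpotent and skew for the
Mukai pairing.
By Lemma~\ref{onX}~(2), no nonzero such class commutes with $\mathfrak a$.

\begin{Lem}\label{onY}
(1) Each $S_i$ is hyperk\"ahler, and $G_i$ fixes its symplectic form.

(2) We have $h_Y \in \mathfrak a$.
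The eigenvalues of $\ad h_Y$ on $\mathfrak a$ lie in $\{-2,0,2\}$, and the
eigenspace for $2$ is $H^2(Y,\C)$ acting by cup product.
\end{Lem}

\begin{proof}
(1) Suppose that the assertion fails for $S_i$.
Then $H^2(\cO_{S_i})^{G_i}=0$ and $H^0(\bigwedge^2T_{S_i})^{G_i}=0$, so that
$HT^2(S_i)^{G_i}=H^1(T_{S_i})^{G_i}$.
Let $a_i$ be a $G_i$-invariant ample class on $S_i$.
For $\xi \in H^1(T_{S_i})^{G_i}$, the commutator of $\xi$ with $a_i$ is the
cup product with the contraction of $a_i$ by $\xi$.
This contraction lies in $H^2(\cO_{S_i})^{G_i}=0$.
Hence the sum $a \in H^2(Y,\R)$ of the $G$-translates of $a_i$ commutes with
$HT^2(Y)$.
Since $a$ is real, it commutes with $\mathfrak a$, a contradiction.

(2) By (1) we can apply (c) to $Y$.
The sum of the simple ideals of $\mathfrak l$ which are not in $\mathfrak l'$
is defined over $\R$ and commutes with $\mathfrak l'$.
If it were nonzero, it would contain a nonzero class of $H^2(Y,\R)$, a
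contradiction.
Thus $\mathfrak l \subset \mathfrak l'$, and the assertion follows from (c).
\end{proof}

Let $F_Y^k=\bigoplus_{j \ge k}H^j(Y,\Q) \subset V$.
The graded piece $\gr^k\Lambda$ for this filtration is a lattice in
$H^k(Y,\Q)$, and $h'$ makes it an integral Hodge structure of weight $k$.

\begin{Lem}\label{cusps}
Up to isomorphism, there are only finitely many possibilities for the group
$\NS(Y)$ with its degree form, and for the Hodge structure $\gr^n\Lambda$.
\end{Lem}

\begin{proof}
Let $\mathbf A \subset GL(V)$ be the connected semisimple $\Q$-group with Lie
algebra $\mathfrak a$.
Let $\mathbf M \subset \mathbf A$ be the smallest $\Q$-subgroup containing
the circle $\exp(\sqrt{-1}\,\theta h')$, $\theta \in \R$.
It is the Hodge group of a polarizable Hodge structure, hence reductive.
So the identity component $\mathbf Z$ of its centralizer in $\mathbf A$ is
reductive.
The stabilizer $\Gamma$ of $\Lambda$ in $\mathbf Z(\Q)$ is an arithmetic
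group.
These groups depend only on $X$.

The operator $h_Y$ is rational, commutes with $h'$, and belongs to
$\mathfrak a$.
Therefore it is the derivative of a cocharacter
$\lambda_Y: \mathbf G_m \to \mathbf Z$ defined over $\Q$, whose weights on
$V$ lie in $[-n,n]$.
Every such cocharacter is conjugate under $\mathbf Z(\Q)$ to a cocharacter of
a fixed maximal split torus, and that torus has only finitely many
cocharacters $\lambda$ with weights in $[-n,n]$.
The filtration defined by $\lambda$ is stabilized by a parabolic
$\Q$-subgroup $\mathbf P$, and the set
\[
\Gamma \backslash \mathbf Z(\Q)/\mathbf P(\Q)
\]
is finite (\cite{Borel} \S 15).
Hence the filtrations $F_Y$ fall into finitely many $\Gamma$-orbits.
Since $\Gamma$ preserves $\Lambda$, $h'$ and $\mathfrak a$, it is enough to
recover the objects in the lemma from these data and $F_Y$, up to finite
ambiguity.

This is clear for $\gr^n\Lambda$.
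We have
\[
\gr^0\Lambda=\Z \cdot 1, \qquad
\gr^2\Lambda=H^2(Y,\Z)/\text{torsion}, \qquad
\gr^{2n}\Lambda=\Z \cdot [\text{point}],
\]
and $\NS(Y)$ is the kernel of $h'$ on $\gr^2\Lambda$.
By Lemma~\ref{onY}~(2), the elements of $\mathfrak a$ which send $F_Y^k$ into
$F_Y^{k+2}$ for every $k$ are exactly the cup products with classes
$x \in H^2(Y)$.
Such an element sends $1 \in \gr^0\Lambda$ to $x$, and its $n$-th power sends
$1$ to $x^n$.
So the degree form is determined up to the signs of the generators of
$\gr^0\Lambda$ and $\gr^{2n}\Lambda$.
\end{proof}

Next we bound the covering $M$.
We use Huybrechts' method of deforming a positive class into an ample one
(\cite{Huybrechts}).
We put $N_i=\NS(S_i)^{G_i}$, equipped with the form $q$.

\begin{Lem}\label{types}
The order of $G$ is bounded, and $A$ has a $G$-invariant ample class of
bounded degree.
There are only finitely many possibilities for the deformation types of the
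$S_i$ and for the lattices $N_i$.
\end{Lem}

\begin{proof}
The set $\{x \in \NS(Y)_{\R} \mid x^n \ne 0\}$ has finitely many connected
components, and each contains an integral point.
By Lemma~\ref{cusps}, there is a class $L \in \NS(Y)$ with bounded $L^n$ in
the component which contains the ample cone.
On $\NS(M)=\NS(A) \oplus \bigoplus \NS(S_i)$ we have
\begin{equation}\label{product}
x^n=\frac{n!}{(\dim A)!\prod (\dim S_i)!}\; x_A^{\dim A}
\prod_i c_i\, q(x_i)^{(\dim S_i)/2},
\end{equation}
where the $c_i$ are the Fujiki constants.
None of the factors vanishes along a path from an ample class to $L$.
Therefore, if $L_A+\sum L_i$ is the pull-back of $L$, then $L_A$ is ample and
$L_i \in N_i$ lies in the positive cone.

Since $G_i$ fixes the symplectic form, the periods of the $G_i$-equivariant
small deformations of $S_i$ on which $L_i$ stays of type $(1,1)$ fill an open
subset of the period domain of $L_i^{\perp} \cap H^2(S_i,\Z)^{G_i}$.
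For a very general such deformation $S_i'$, the invariant rational classes of
type $(1,1)$ are the multiples of $L_i$.
As $q(L_i)>0$, the manifold $S'_i$ is projective (\cite{Huybrechts}).
It has an invariant ample class, hence $L_i$ is ample on $S_i'$.
We do this for one factor in each $G$-orbit and extend by $G$.
We obtain a small deformation $Y'=(A \times \prod S_i')/G$ of $Y$ on which
$L$ is ample.

By \cite{KM}, the varieties $Y'$ belong to finitely many smooth projective
families.
A small deformation of the covering in (b) is again a product, and is again
minimal.
So $|G|$ and the deformation types of the $S_i$ are locally constant in such
families, and take finitely many values.
By (\ref{product}), $L_A$ has bounded degree.

The lattice $\NS(M)^G$ lies between $\NS(Y)$ and $|G|^{-1}\NS(Y)$.
So there are finitely many possibilities for it together with its degree
form.
By (\ref{product}) and Gauss' lemma, there are finitely many possibilities
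for the integral quadratic form $x \mapsto q(x_i)$ on it.
The quotient by the radical of this form is $N_i$.
\end{proof}

The class $L$ need not be ample on $Y$ itself.
The following proposition provides one which is.

\begin{Prop}\label{ample}
Fix a deformation type of hyperk\"ahler manifolds and a lattice $N$.
Then there is a constant $c$ with the following property.
If a finite group $H$ acts on a projective manifold $S$ of this type and
$\NS(S)^H \cong N$, then $S$ has an $H$-invariant ample class $a$ with
$q(a) \le c$.
\end{Prop}

\begin{proof}
We may assume that $N$ has rank at least $2$, so that $b_2(S) \ge 4$.
We use the primitive MBM classes $z \in H^2(S,\Z)$.
They have negative square, and they form a set which is invariant under
parallel transport.
The hyperplanes $z^{\perp}$, for those $z$ which are of type $(1,1)$, cut the
positive cone into chambers.
The K\"ahler cone is one of them, and every chamber is the K\"ahler cone of a
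marked manifold with the same period in the same component of the marked
moduli space (\cite{AV1}, \cite{Markman} \S 5).

\vskip .5pc

(1) Assume that $b_2(S) \ge 5$.
Then $q(z) \ge -C$ for a constant $C$ depending only on the deformation type
(\cite{AV3}).
An MBM class $z \in \NS(S)$ restricts to an element $\bar z$ of the dual
lattice $N^*$.
We have $q(\bar z) \ge q(z)$, because the orthogonal complement of $N$ in
$\NS(S)$ is negative definite.
Hence the cone of invariant ample classes contains a chamber of the
arrangement
\[
\{w^{\perp} \mid w \in N^*,\ -C \le q(w)<0\}
\]
in the positive cone of $N_{\R}$.
The group of isometries of $N$ preserving the positive cone acts on this
arrangement.
It has a rational polyhedral fundamental domain, which meets only finitely
many of the hyperplanes inside the positive cone (\cite{MY}
Proposition~3.4).
So there are finitely many orbits of chambers, and it suffices to choose an
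integral point in one chamber from each orbit.

\vskip .5pc

(2) Assume that $b_2(S)=4$.
Then $N=\NS(S)$, and its orthogonal complement $T$ in $H^2(S,\Z)$ is positive
definite of rank $2$.
So the embedding of $N$ determines the period up to conjugation.
There are finitely many primitive embeddings up to isometry, and the
monodromy group has finite index in the orthogonal group.
By the global Torelli theorem (\cite{Verbitsky}, \cite{Markman}), the
manifolds $S$ fall into finitely many birational classes.
It is therefore enough to prove that a given $S$ has only finitely many
hyperk\"ahler birational models up to isomorphism.

The translates of a rational polyhedral cone by birational automorphisms
cover the interior of the movable cone (\cite{Markman} Theorem~6.25).
The chambers are locally finite inside the positive cone by \cite{BCHM}.
Thus we only have to exclude a sequence of MBM classes $z_k \in N$ whose
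walls converge to the ray of an isotropic vector $e \in N$.
For such a sequence we have
\begin{equation}\label{limit}
q(e,z_k) \ne 0, \qquad q(e,z_k)^2/q(z_k) \to 0,
\end{equation}
as one sees by writing $z_k$ in an isotropic basis of $N_{\Q}$.

We fix $0 \ne v \in T$ and put $a=v+e$.
Then $q(a)=q(v)>0$ and $q(a,z_k)=q(e,z_k)$.
The orthogonal complement of $a$ and $z_k$ is a positive definite plane.
By the surjectivity of the period map, there is a projective deformation
$S_k$ of $S$ such that $\NS(S_k)_{\Q}$ is spanned by $a$ and $z_k$.
After changing the sign of $a$ if necessary, $a$ lies in its positive cone.
The rays of this cone form a hyperbolic line, and by (\ref{limit}) the
distance from $a$ to the wall $z_k^{\perp}$ is positive and tends to $0$.
We choose $S_k$ so that its ample cone is the chamber which contains $a$ or,
if $a$ lies on a wall, the chamber adjacent to $a$ on the side of
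$z_k^{\perp}$.

If $a$ is ample on $S_k$, then a fixed multiple of $a$ is very ample by
\cite{KM}.
Otherwise $a$ is nef and big, and the length of the ample cone tends to $0$.
In this case a fixed multiple of $a$ is free (\cite{Kollar}).
For a general member $D$ of that linear system, the pairs $(S_k,\frac 12D)$
are klt with nef and big log canonical divisors of fixed volume, and such
pairs form a bounded family (\cite{MST}).
In either case $S_k$ has a very ample class $A_k$ of bounded degree whose
distance from the boundary of the ample cone tends to $0$.

We show that this is impossible.
Let $m=\dim S$, and let $E$ be a prime divisor on $S_k$ of degree
$\delta=E \cdot A_k^{m-1}$.
For any given point, a general linear projection $\pi: S_k \to \mathbf P^m$
yields a divisor $\pi^*\pi_*E-E \in |\delta A_k-E|$ which avoids that point.
Hence $(E \cdot A_k^{m-1})A_k-E$ is nef for every pseudo-effective class $E$.
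We take $E=A_k+x$, where $q(A_k,x)=0$ and $q(x) \ge -q(A_k)$.
Then $(A_k^m-1)A_k-x$ is nef for all such $x$.
So the nef cone contains a ball around $A_k$ whose radius is bounded from
below, a contradiction.
\end{proof}

We now finish the proof of the theorem.
By Lemma~\ref{types} and Proposition~\ref{ample}, $M$ has a $G$-invariant
ample class of bounded degree.
Its multiple by $|G|$ descends to $Y$.
By \cite{KM}, all the partners $Y$ are fibers of a single smooth polarized
family of varieties with trivial canonical bundles over a base $W$ of finite
type.

The lattices $\gr^n\Lambda$ of the fibers form an integral variation of Hodge
structure on $W$.
We polarize it by means of the Lefschetz decomposition, multiplying the form
by an integer to make it integral.
The discriminant takes finitely many values.
An integral Hodge structure has only finitely many polarizations of a given
discriminant up to automorphism.
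This is proved in \cite{NN} for weight one, and the proof uses only that the
endomorphism algebra is semisimple with an involution.
By Lemma~\ref{cusps}, the partners thus give finitely many polarized Hodge
structures.

The locus in $W$ where the fiber has one of these is algebraic, because it is
the image of a locus of Hodge classes of bounded norm (\cite{CDK}).
We divide it into finitely many smooth connected strata.
The period map is constant on each stratum.
Since the map
\[
H^1(T_Y) \to \operatorname{Hom}(H^{n,0}(Y),H^{n-1,1}(Y))
\]
is injective when $\omega_Y \cong \cO_Y$, the Kodaira-Spencer map vanishes
there.
Hence the fibers over each stratum are isomorphic to each other, and the
theorem is proved.
\end{proof}

\section{Minimal models}

The generic fiber of the Iitaka fibration of a good minimal model has torsion
canonical class.
We show that the finiteness problem, up to birational equivalence, depends
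only on the geometric generic fiber.
We say that a smooth projective variety $F$ with torsion canonical class
\emph{satisfies the cone conjecture} if the ample cone is covered by the
$\Aut(F)$-translates of a rational polyhedral cone contained in the nef cone.
The algebraic closure of the function field of a complex variety is
abstractly isomorphic to $\C$, so results over $\C$ apply to geometric
generic fibers.

\begin{Thm}\label{minimal}
Let $X$ be a smooth projective variety such that $K_X$ is semiample, let
$f: X \to B$ be the morphism to its canonical model, and let $F$ be the
geometric generic fiber of $f$.
Assume that $F$ has only finitely many Fourier-Mukai partners, and that each
of them satisfies the cone conjecture.
Then the Fourier-Mukai partners of $X$ are good minimal models with canonical
model $B$, and they fall into finitely many birational classes over $B$.
\end{Thm}

\begin{proof}
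Let $K$ be the function field of $B$, and let $B^0$ be a smooth dense open
subset of $B$ over which $f$ is smooth.
Let $Y$ be a partner of $X$.
The following lemma is a variant of results in \cite{Toda} and \cite{LO}.
We need the fact that $B^0$ does not depend on $Y$.

\begin{Lem}\label{linear}
The divisor $K_Y$ is semiample and defines a morphism $g: Y \to B$.
The generic fibers $X_K$ and $Y_K$ are derived equivalent over $K$.
Moreover $g$ is smooth over the generic point of every prime divisor of
$B^0$.
\end{Lem}

\begin{proof}
Let $P$ be the kernel of the equivalence.
Since equivalences commute with Serre functors, there are an isomorphism of
the canonical rings and isomorphisms
$P \otimes p_1^*\omega_X^m \cong P \otimes p_2^*\omega_Y^m$ which identify
the multiplications by corresponding sections (\cite{Toda}).
The support of $P$ maps onto both factors.
It follows that $K_Y$ is semiample with canonical model $B$, and that $P$ is
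supported on $X \times_B Y$.

Let $U=\operatorname{Spec}R \subset B^0$ be an affine open subset defined by
the non-vanishing of a pluricanonical section.
The restriction $P_U$ of $P$ to $X_U \times Y_U$ gives an equivalence between
the derived categories of quasi-coherent sheaves on $X_U$ and $Y_U$.
The two homomorphisms $R \to \End(P_U)$ coincide, and
\[
\operatorname{Ext}^i(P_U,P_U) \cong HH^i(X_U)=0 \qquad (i<0).
\]
So the truncation $\tau_{\le 0}R\End(P_U)$ is the ordinary ring $\End(P_U)$,
and the homomorphism of dg algebras $R \otimes R \to R\End(P_U)$ factors
through $R$.
This makes $P_U$ the direct image of a complex on $X_U \times_U Y_U$; the
fiber product is also the derived one, as $f$ is flat over $U$.
Thus the equivalence is $R$-linear.

By base change we obtain an equivalence for the generic fibers, and for the
fibers $X_b$ and $Y_b$ over any closed point $b \in U$ over which $g$ is
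flat.
Let $y \in Y_b$.
The total $\operatorname{Ext}$ group from any perfect complex to $\cO_y$ is
finite dimensional.
The corresponding object on the smooth projective variety $X_b$ has the same
property, hence is perfect.
Therefore $\cO_y$ is perfect, and $Y_b$ is smooth.
Since $g$ is flat over $B^0$ outside a subset of codimension $2$, the last
assertion follows.
\end{proof}

In particular $Y_{\bar K}$ is a partner of $F$.
So we may restrict ourselves to those $Y$ for which $Y_{\bar K}$ is
isomorphic to a fixed variety $F'$.
We may assume that $d=\dim F'>0$.

\begin{Lem}\label{polarization}
There are ample line bundles $L$ on the varieties $Y_K$ such that the pairs
$(Y_{\bar K},L)$ fall into finitely many isomorphism classes.
\end{Lem}

\begin{proof}
Let $\Pi$ be a cone as in the cone conjecture for $F'$, and let $e_j$ be
nonzero integral generators of $\Pi$.
If $a=\sum t_je_j$ with $t_j \ge 0$ is an integral ample class, then
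$a^d \ge t_j\,(a^{d-1} \cdot e_j) \ge t_j$.
So $\Pi$ contains only finitely many integral ample classes of bounded
degree.

Let $\Gamma$ be the group of all automorphisms of $\NS(F')$ which preserve
the ample cone and the degree form.
The stabilizer of an ample class in $\Gamma$ is finite by the Hodge index
theorem.
The cones $\gamma\Pi \cap \Pi$ for $\gamma \in \Gamma$ are finite in number
(\cite{Looijenga} Theorem~3.8).
We choose an integral ample class $x$ in each of them which meets the ample
cone.
Then $\gamma^{-1}x$ is an integral ample class in $\Pi$ of the same degree as
$x$.
Hence the set $\Sigma$ of those $\gamma$ for which $\gamma\Pi \cap \Pi$ meets
the ample cone is finite.

A finite subgroup of $\Gamma$ fixes an ample class, which we can move into
$\Pi$.
So it is conjugate to a subgroup contained in $\Sigma$.
It follows that it fixes an integral ample class of bounded degree.
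We apply this to the image of $\operatorname{Gal}(\bar K/K)$ acting on
$\NS(Y_{\bar K})$, and obtain a Galois invariant ample class $a$ of bounded
degree.

A bounded multiple of $a$ comes from a line bundle on $Y_K$.
Indeed, the image of $K_0(Y_K)$ in the Galois invariant part of the numerical
Grothendieck group of $Y_{\bar K}$ has finite index, by a trace argument.
By Lemma~\ref{linear} this index $r$ is the same as for $X_K$.
Thus $r$ times the class of a line bundle of class $a$ comes from
$K_0(Y_K)$.
Its determinant is a line bundle $L$ on $Y_K$ of class $ra$.

By the first paragraph, the classes $ra$ are finite in number modulo
$\Aut(F')$.
It remains to consider line bundles in one numerical class.
Since $c_1(F')=0$, the group $\Aut^0(F')$ is an abelian variety of dimension
$h^1(\cO_{F'})$, and $\Aut(F',L)$ is finite.
So the homomorphism $\Aut^0(F') \to \operatorname{Pic}^0(F')$ given by
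$u \mapsto u^*L \otimes L^{-1}$ is surjective.
Hence $\Aut^0(F')$ has finitely many orbits on the line bundles numerically
equivalent to $L$.
\end{proof}

We fix one partner $Y^0$ with its line bundle $L^0$, and consider those $Y$
for which $(Y_{\bar K},L) \cong (Y^0_{\bar K},L^0)$.
The scheme $I$ of such isomorphisms is finite and \'etale over $K$, and its
degree is the order of the finite group $H=\Aut(Y^0_{\bar K},L^0)$.

\begin{Lem}\label{unramified}
The scheme $I$ is unramified along every prime divisor $D$ of $B^0$.
\end{Lem}

\begin{proof}
Let $R$ be the strict henselization of the local ring of $B$ at $D$.
Let $R'$ be a finite Galois extension of $R$ over whose fraction field all
points of $I$ and of $H$ are defined.
By Lemma~\ref{linear}, $Y_{R'}$ and $Y^0_{R'}$ are smooth over $R'$.
Their closed fibers define discrete valuations $v$ and $v^0$ of their
function fields.
These fibers have torsion canonical classes, so they are not ruled.
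Hence any point $\phi$ of $I$ carries $v$ to $v^0$ (\cite{MM}).

An element $\tau$ of the Galois group of $R'$ acts trivially on the residue
fields of $v$ and $v^0$.
So $\phi$ and its conjugate $\phi^{\tau}$ induce the same isomorphism of the
residue fields.
Therefore $u=\phi^{\tau} \circ \phi^{-1} \in H$ acts on the valuation ring of
$v^0$, and trivially on its residue field.
It also fixes a uniformizer, namely one of $R'$.
Since $u$ has finite order and the characteristic is zero, $u$ is the
identity.
Thus $\phi^{\tau}=\phi$.
\end{proof}

By the purity of the branch locus, $I$ extends to a finite \'etale covering
of $B^0$ of degree $|H|$.
There are only finitely many such coverings, since $\pi_1(B^0)$ is finitely
generated.
Hence there is a finite Galois extension $K_1$ of $K$, independent of $Y$,
over which all the schemes $I$ and the group $H$ are split.
The varieties $Y_K$ are then twists of $Y^0_K$ by elements of the finite set
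$H^1(\operatorname{Gal}(K_1/K),H)$.
So they are finite in number up to $K$-isomorphism, which proves the theorem.
\end{proof}

\begin{Cor}\label{corollary}
Let $X$ be a smooth projective variety such that $K_X$ is semiample.

(1) If the geometric generic fiber of the Iitaka fibration is a hyperk\"ahler
manifold, an abelian variety, or of dimension at most $2$, then the
Fourier-Mukai partners of $X$ fall into finitely many birational classes.

(2) If $\kappa(X) \ge \dim X-2$, then $X$ has only finitely many
Fourier-Mukai partners up to isomorphism.
\end{Cor}

\begin{proof}
(1) We check the assumptions of Theorem~\ref{minimal}.
The partners of a hyperk\"ahler manifold are hyperk\"ahler, and those of an
abelian variety are abelian (\cite{HN}).
They are finite in number by Theorem~\ref{symplectic} and \cite{Orlov}
respectively, and in dimension at most $2$ by \cite{BM}.
The cone conjecture holds for surfaces (\cite{cone}) and for abelian
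varieties (\cite{PS}).
It holds for hyperk\"ahler manifolds by \cite{AV2} and \cite{AV3} if
$b_2 \ge 5$.
If $b_2 \le 4$, the Picard number is at most $2$, and it holds by
\cite{Oguiso}.

(2) A Calabi-Yau fibration with terminal total space and relative dimension
at most $2$ has only finitely many minimal models over its base up to
isomorphism.
This is proved in \cite{BCHM} for relative dimension $0$, in \cite{cone} for
threefolds, and in \cite{Li} in general.
We apply it to each of the birational classes given by
Theorem~\ref{minimal}.
\end{proof}

\begin{Rem}
By the abundance theorem in dimension three, Corollary~\ref{corollary}~(2)
covers every smooth projective threefold whose canonical divisor is nef and
not numerically trivial.
In the remaining cases of Corollary~\ref{corollary}~(1), the full conjecture
for $X$ follows from the finiteness of minimal models for its partners.
\end{Rem}

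\end{document}
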